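\documentclass[12pt]{article}
\usepackage{fullpage, amsmath, amssymb, amsthm, hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Qp}{\mathbb{Q}_p}
\newcommand{\Zp}{\mathbb{Z}_p}
\newcommand{\Cp}{\mathbb{C}_p}
\newcommand{\II}{\mathbb{I}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\R}{\mathcal{R}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\kk}{\mathbf{k}}
\newcommand{\rig}{\mathrm{rig}}
\newcommand{\pst}{\mathrm{pst}}
\newcommand{\st}{\mathrm{st}}
\newcommand{\crys}{\mathrm{crys}}
\newcommand{\ho}{\widehat{\otimes}}
\newcommand{\pg}{(\varphi,\Gamma)}
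\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Frac}{Frac}

\title{Panchishkin filtrations of $\Lambda$-adic Galois representations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $V$ be a representation of the Galois group of a $p$-adic field, of any rank, over a finite extension of the Iwasawa algebra. Suppose that its arithmetic specializations of large weight $k$ are de Rham with Hodge-Tate weights $O(k)$. We prove that $V$ is a successive extension of twists of de Rham families by powers of the universal cyclotomic character. This is a converse to the ordinarity of Hida families. Nothing is assumed about Frobenius eigenvalues or inertial types.
\end{abstract}

\tableofcontents

\section*{Introduction and notations}

The Galois representation carried by a Hida family is defined over a finite extension of the Iwasawa algebra, its arithmetic specializations of large weight are de Rham at $p$, and it is reducible at $p$ \cite{H,W}. In his Iwasawa theory of $p$-adic deformations of motives \cite{G}, Greenberg imposes a version of the last property, the Panchishkin condition, in order to define Selmer groups. For a single de Rham representation such a reducibility is a real restriction. Coleman families of positive slope show that it remains one over an affinoid base. One is led to ask whether it is a restriction over the Iwasawa algebra. In other words, can the Hodge-Tate weights of a $\Lambda$-adic family move apart without the family being reducible?

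In this paper we show that they cannot, in any rank and over any $p$-adic field. To our knowledge this was open even for representations of $G_{\Qp}$ of rank two.

To state the result, put $q=p$ if $p$ is odd and $q=4$ if $p=2$. Let $\chi$ be the cyclotomic character, which has Hodge-Tate weight $1$ in our convention, and set
\[
\ell=\frac{\log\chi}{\log(1+q)}:G_{\Qp}\to\Zp,\qquad \Lambda=\Zp[[w]],\qquad \kappa=(1+w)^{\ell}.
\]
Let $\W$ be the open unit disc with coordinate $w$. The Sen weight of $\kappa$ is the function $\kk=\log(1+w)/\log(1+q)$ on $\W$. For $k\in\Z$ and $\zeta\in\mu_{p^\infty}$, the \emph{arithmetic point} $(k,\zeta)$ is given by $1+w=(1+q)^k\zeta$.

Let $K$ be a finite extension of $\Qp$, and let $\II\supset\Lambda$ be a normal domain which is finite over $\Lambda$. An \emph{$\II$-adic representation} of $G_K$ is a module $V=V^\circ[1/p]$, where $V^\circ$ is a finite torsion-free $\II$-module with a continuous linear action of $G_K$. We write $V_x$ for its fiber at a maximal ideal $x$ of $\II[1/p]$.

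\begin{defn}\label{def:adr}
We call $V$ \emph{arithmetically de Rham} if infinitely many $\zeta\in\mu_{p^\infty}$ have the following property. There is a constant $C$ such that, for every integer $k\geq C$ and every $x$ over $(k,\zeta)$, the representation $V_x$ is de Rham with Hodge-Tate weights in $[-Ck,Ck]$.
\end{defn}

\begin{defn}
A \emph{Panchishkin filtration} of $V$ is a finite decreasing filtration $(\mathrm{Fil}^mV)_{m\in\Z}$ by $G_K$-stable direct summands such that every fiber of $\mathrm{gr}^mV\otimes\kappa^{-m}$ is de Rham, for every $m$.
\end{defn}

If $\mathrm{gr}^0V=0$, then at arithmetic points of large weight $\mathrm{Fil}^1V$ carries exactly the positive Hodge-Tate weights. It is thus the subrepresentation required by Greenberg. Our main result is as follows.

\begin{theorem}\label{thm:main}
An $\II$-adic representation $V$ of $G_K$ is arithmetically de Rham if and only if it has a Panchishkin filtration. This filtration is unique, and all fibers of all the $\mathrm{gr}^mV\otimes\kappa^{-m}$ become semi-stable over a single finite extension of $K$.
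\end{theorem}

We record the two extreme cases.

\begin{cor}
Let $V$ be arithmetically de Rham of rank $d$.
\begin{enumerate}
\item[(1)] If $V\otimes\Frac\II$ is irreducible, then $V$ is the twist by a power of $\kappa$ of a family all of whose fibers are de Rham.
\item[(2)] Suppose that at the points of Definition \ref{def:adr} the set of Hodge-Tate weights is $\{m_ik+b_i\}_{1\le i\le d}$, for fixed integers $b_i$ and $m_1>\dots>m_d$. Then $V$ is a successive extension of characters $\kappa^{m_i}\chi^{b_i}\psi_i$, with each $\psi_i$ of finite order on inertia.
\end{enumerate}
\end{cor}

The closest earlier results concern the eigencurve. Coleman and Mazur \cite{CM} asked whether its components of finite degree over weight space are ordinary. For components which are finite over weight space, this follows from the halo theorems of Liu, Wan and Xiao \cite[Proposition 3.24]{LWX} and Diao and Yao \cite{DY} by an argument of Chenevier. Hattori and Newton \cite{HN} reduced the question to that case. These results are global, have rank two, and start from a family of finite slope. Conti \cite{Con} studies families of eigenforms of infinite slope, assuming that a Frobenius eigenvalue varies analytically. The theorems on interpolation of periods \cite{Ki,KPX,L} make the same kind of assumption. For extension classes in Iwasawa cohomology, a statement of the same nature as Theorem \ref{thm:main} is Berger's theorem on universal norms \cite{B05}.

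Here the Frobenius eigenvalues have to be constructed as functions on the base. We study periods through their Gauss valuations at irrational radii. Modulo $p$, the resulting valued field at a deeply ramified arithmetic point coincides with a field of functions on a circle in $\W$ with coefficients in $\Cp$. This form of tilting \cite{FF,Sch} shows that the Sen weights of the family determine the inertial types of its fibers (\S2). The congruences between arithmetic points with the same $\zeta$ then bound the slopes, so the Frobenius eigenvalues are algebraic over $\Lambda$ (\S3). Finally, the valuation of a period is a concave function of two radii, one of which is a radius in $\W$. Concavity forces the relevant eigenvalues to be units (\S4).

\section*{Notations}

We normalize $v(p)=1$. For a finite extension $L$ of $\Qp$, we write $I_L$ for its inertia group, $L_0$ for its maximal unramified subfield, and $\Gamma_L=\mathrm{Gal}(L(\mu_{p^\infty})/L)$. Put $\Gamma=\Gamma_{\Qp}$. By Frobenius eigenvalues over $L$ we mean eigenvalues of $\varphi^{[L_0:\Qp]}$. The letter $C$ denotes constants which may change from line to line.

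Let $\Cp^\flat$ be the tilt of $\Cp$, with valuation $v^\flat(a)=v(a^\sharp)$. Let $\varepsilon\in\Cp^\flat$ be a compatible system of primitive $p$-power roots of unity, and put $T=[\varepsilon]-1$ and $t=\log[\varepsilon]$. Let $E\subset\overline{\Q}_p$ be finite over $\Qp$ with uniformizer $\pi$. For $r>0$, the ring $E\otimes_{E_0}W(\OO_{\Cp^\flat})[1/p,1/[\varepsilon-1]]$ has the Gauss valuation
\[
v_r\Big(\sum\pi^i[a_i]\Big)=\min_i\big(iv(\pi)+rv^\flat(a_i)\big);
\]
see \cite{FF}. We denote the completion by $H_{E,r}$ and put $H_r=H_{\Qp,r}$. The group $I_{\Qp}$ acts $E$-linearly on $H_{E,r}$, and so does $G_{\Qp}$ if $E/\Qp$ is totally ramified. For a period $f$, the function $r\mapsto v_r(f)$ is concave and piecewise affine, and $v_r(\varphi f)=v_{pr}(f)$. For small $r$ we have $v_r(T)=pr/(p-1)$. The valuation of a vector of periods of a Galois representation is the least valuation of its coordinates in a basis of a stable lattice.

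We write $\R_{L,S}$ for the Robba ring of $L$ with coefficients in an affinoid algebra $S$, and $D_{\rig,L}(V_S)$ for the $\pg$-module of a family $V_S$ \cite{BC,KL}. We omit $L$ when $L=\Qp$. A superscript $J$, for a closed interval $J$ near $0$ with rational endpoints, denotes completion for the valuations $v_r$ with $r\in J$. The module $D_{\rig,L}(V_S)^J$ becomes equal to $V_S$ after extension of scalars to the corresponding period ring. We use the following facts.
\begin{enumerate}
\item[(A)] For a $p$-adic representation $U$ we have $D_{\rig,L}(U)^{\Gamma_L}=D^+_{\crys,L}(U)\subset U\otimes\widetilde{\mathbf B}^+_{\rig}$. Its Frobenius eigenvalues have valuation $\geq0$. It equals $D_{\crys,L}(U)$ if $U$ is de Rham with non-positive weights \cite[\S3]{B02}.
\item[(B)] The cohomology of a $\pg$-module $D$ over $S$ is computed by a perfect complex which commutes with base change \cite{KPX}. So the locus where $H^0(D_x)\neq0$ is Zariski closed. If $M(S)$ is a smooth connected curve, then $H^0(D)$ is finite projective, and $H^0(D)\otimes k(x)\to H^0(D_x)$ is injective for all $x$ and bijective for almost all $x$.
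\item[(C)] Over a smooth affinoid curve, consider a morphism from a $\pg$-module to one of rank one which is nonzero on every fiber. Its cokernel is killed by a power of $t$, and its kernel is a $\pg$-module \cite[Lemmas 2.3 and 2.4 and their proofs]{L}.
\end{enumerate}

\section{Approximate invariants}

\begin{defn}
Let a group $G$ act isometrically on a complete valued field $H$, and isometrically and semilinearly on a finite-dimensional valued $H$-vector space $M$. For $\delta>0$, a nonzero vector $e\in M$ is \emph{$\delta$-invariant} if $v(ge-e)\geq v(e)+\delta$ for all $g\in G$.
\end{defn}

On a line this notion does not depend on the choice of the valuation.

\begin{lemma}\label{lem:flag}
Suppose that $M$ has dimension $d$ and has a $G$-stable full flag. If $M$ has a $\delta$-invariant vector, then some graded piece has a $\delta/d$-invariant vector.
\end{lemma}
\begin{proof}
Let $e$ be $\delta$-invariant, let $M'$ be the step of codimension one, and let $\bar e$ be the image of $e$ in $M/M'$. Put $\delta'=\delta(d-1)/d$. If $v(\bar e)\leq v(e)+\delta'$, then $\bar e$ is $\delta/d$-invariant. Otherwise some $e'\in M'$ satisfies $v(e-e')>v(e)+\delta'$. Then $e'$ is $\delta'$-invariant, and we conclude by induction.
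\end{proof}

For the rest of this section $r$ is irrational. Every nonzero $f\in H_{E,r}$ is then of the form $\pi^i[a](1+f')$ with $v_r(f')>0$, so $H_{E,r}$ is a field. We define the \emph{winding number} $\omega(f)\in\Q$ by
\[
v_r(f)\in\Q+\omega(f)r,
\]
and likewise for vectors. For a period it is the derivative at $r$ of its Gauss valuation.

For irrational $y>0$, let $\CC_y$ be the field of series $\sum_{i\in\Z}a_iw^i$ with $a_i\in\Cp$ and $v(a_i)+iy\to\infty$. Its valuation is $v_y=\min(v(a_i)+iy)$. It contains $\OO(\W)$, and $G_{\Qp}$ acts on it through the coefficients.

\begin{lemma}\label{lem:tilt}
Write $r=p^j\rho$ with $j\in\Z$ and $1<\rho<p$, and put $y=v(\pi)/\rho$. For $\lambda\in\mathbb R$, the rule $\pi^i[a]\mapsto w^i(a^{p^j})^\sharp$ induces an additive $I_{\Qp}$-equivariant bijection
\[
\frac{\{f\in H_{E,r}:v_r(f)\geq\lambda\}}{\{f:v_r(f)\geq\lambda+1\}}\longrightarrow
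\frac{\{f\in\CC_y:\rho v_y(f)\geq\lambda\}}{\{f:\rho v_y(f)\geq\lambda+1\}},
\]
and these bijections are compatible with products.

Suppose moreover that $E/\Qp$ is totally ramified and that $x\in\W(E)$ has $w(x)=\pi$. Let $V^\circ$ be a finite free $\Lambda$-module with an action of $I_L$, and let $\delta\leq1$. Then $V_x\otimes_EH_{E,r}$ has a $\delta$-invariant vector if and only if $V^\circ\otimes_\Lambda\CC_y$ has a $\delta/\rho$-invariant vector.
\end{lemma}
\begin{proof}
If $v^\flat(a')\geq v^\flat(a)$, then $[a]+[a']-[a+a']$ is an integral multiple of $p[a]$, and $a^\sharp+a'^\sharp-(a+a')^\sharp$ is an integral multiple of $pa^\sharp$. As $\rho>1$, both sides are therefore identified with
\[
\bigoplus_{i\in\Z}\ \{a\in\Cp^\flat:iv(\pi)+rv^\flat(a)\geq\lambda\}\big/\{a:iv(\pi)+rv^\flat(a)\geq\lambda+1\}.
\]
The rule is multiplicative and equivariant on monomials, which proves the first assertion. For the second, note that the bijection for $\lambda=0$ sends $h(\pi)$ to $h(w)$ for every $h\in\Lambda$. It therefore matches the matrices of the two actions.
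\end{proof}

For a continuous homomorphism $\nu:G_L\to\Zp$, let $v(\nu)$ be the minimum of $v(\nu(g))$ over $g\in I_L$. We write $\breve L$ for the completed maximal unramified extension of $L$.

\begin{lemma}\label{lem:tate}
Given $L$ and $\delta>0$, there is a constant $C$ with the following property. Let $y>0$ be irrational, let $h\in w\breve{\Z}_p[[w]]$ satisfy $v_y(h)\leq1$, and let $\nu\in\Hom(G_L,\Zp)$. If $\CC_y((1+h)^\nu)$ has a $\delta$-invariant vector for $I_L$, then
\[
v(\nu)\geq-\log_pv_y(h)-C.
\]
\end{lemma}
\begin{proof}
Write the vector as $f=aw^i(1+f')$ with $v_y(f')>0$, and put $\log f=\log a+\log(1+f')$, using the branch with $\log p=0$. Then
\[
v_y\big(\nu(g)\log(1+h)+(g-1)\log f\big)\geq-C\qquad(g\in I_L).
\]
The terms $h^j/j$ have distinct valuations because $v_y(h)$ is irrational. Choosing a power $j$ of $p$ with $1\leq jv_y(h)<p$, we get $v_y(\log(1+h))\leq p+\log_pv_y(h)$. Now take the coefficient of the dominant power of $w$ in $\log(1+h)$. We obtain $z\in\Cp$ with
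\[
v\big(\nu(g)+(g-1)z\big)\geq-\log_pv_y(h)-C\qquad(g\in I_L).
\]
By \cite[\S3]{T}, the restriction of $\Hom(G_L,\Qp)$ to $I_L$ is a finite-dimensional space which injects into $H^1(I_L,\Cp)=\breve L\cdot\ell$. It remains to see that $H^1(I_L,\OO_{\Cp})$ has bounded image in this line. Suppose that $c\ell(g)+(g-1)z'$ is integral for all $g$. By the Ax-Sen-Tate theorem, $z'$ is at bounded distance from the completion of $\breve L(\mu_{p^\infty})$. Applying Tate's normalized trace to $\breve L$ then bounds $c$.
\end{proof}

\begin{cor}\label{cor:noinv}
Fix $L$, $\delta>0$ and an integer $m\neq0$. If $x\in\W(E)$ and $v(w(x))$ is small enough, independently of $E$ and $r$, then $H_{E,r}(\kappa_x^m)$ has no $\delta$-invariant vector for $I_L$.
\end{cor}
\begin{proof}
We may assume $\delta\leq1$. The rule of Lemma \ref{lem:tilt} sends $w(x)$ to some $h\in w\breve{\Z}_p[[w]]$ with $v_y(h)=v(w(x))/\rho$. A $\delta$-invariant vector would give a $\delta/p$-invariant vector in $\CC_y((1+h)^{m\ell})$. Lemma \ref{lem:tate} then bounds $v(w(x))$ from below.
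\end{proof}

\begin{lemma}\label{lem:winding}
Fix $L$ and $r$. There is a constant $C$ with the following property. Let $E/\Qp$ be totally ramified, let $N\geq3$, and let $f\in H_{E,r}$ be $N$-invariant for $G_L$. Then either $\omega(f)=0$ or $|\omega(f)|\geq p^{N-C}$, the absolute value being the real one.
\end{lemma}
\begin{proof}
The decomposition $H_{E,r}=\bigoplus_{0\leq i<[E:\Qp]}\pi^iH_r$ is orthogonal and equivariant. Passing to the dominant component, we may assume $E=\Qp$. Taking the product of the conjugates of $f$ over $G_{\Qp}/G_L$, we may assume $L=\Qp$.

Put $T_m=[\varepsilon^{1/p^m}]-1$. For large $m$ we have $v_r(T_m)=rp^{1-m}/(p-1)$, and the closure $H^{(m)}$ of $\Qp[T_m^{\pm1}]$ in $H_r$ is a field of Laurent series in $T_m$. Let $F_\infty$ be the completed perfection of $\mathbb F_p((\varepsilon-1))$; its absolute Galois group is $\ker\chi$. The closure of $\bigcup H^{(m)}$ is a field which contains $W(\OO_{F_\infty})$.

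By approximation we may assume that $f$ is a finite sum $\sum p^i[a_i]$ with all $a_i$ in a finite Galois extension $F'$ of $F_\infty$. As $F'$ is perfect, there is $a\in\OO_{F'}$ with $rv^\flat(\mathrm{Tr}\,a)\leq1$. The element
\[
\sum_\sigma\sigma([a]f)\Big/\sum_\sigma\sigma[a],\qquad \sigma\in\mathrm{Gal}(F'/F_\infty),
\]
lies in the closure of $\bigcup H^{(m)}$. Its difference with $f$ has valuation at least $v_r(f)+N-1$. So we may assume that $f$ lies in some $H^{(m)}$ and is $(N-1)$-invariant.

Let $i$ and $i'$ be the degrees in $T_m$ of the dominant monomials of $f$ and of $t=p^m\log(1+T_m)$. Then $i'>0$ and $f^{i'}t^{-i}=c(1+f')$ with $c\in\Qp^\times$ and $v_r(f')>0$. If $\chi(\gamma)=1+q$, it follows that
\[
i'\log(\gamma f/f)=i\log(1+q)+(\gamma-1)\log(1+f').
\]
The functional $z\mapsto\mathrm{Res}(z\,dt/t)$ on $H^{(m)}$ is $\gamma$-invariant and sends $1$ to $i'$. Hence
\[
i\log(1+q)=\mathrm{Res}\Big(\log(\gamma f/f)\,\frac{p^m\,dT_m}{(1+T_m)t}\Big).
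\]
The right hand side has valuation at least $N-1+m-v_r(t)$. So the integer $i$ is zero or satisfies $|i|\geq p^{N+m-C}$. Since $\omega(f)=ip^{1-m}/(p-1)$, the lemma follows.
\end{proof}

\section{Sen weights and inertial types}

Until the end of \S4, $V$ is an arithmetically de Rham $\Lambda$-adic representation of $G_{\Qp}$, with $V^\circ$ free of rank $d$. This class is stable under exterior powers and under twists by powers of $\kappa$ and $\chi$. The Sen polynomial of $V$ has coefficients in $\OO(\W)$ \cite{Sen}.

\begin{lemma}
The roots of the Sen polynomial of $V$ are of the form $h_i=m_i\kk+b_i$ with $m_i,b_i\in\Z$.
\end{lemma}
\begin{proof}
Fix $\zeta$ as in Definition \ref{def:adr}, and view the Sen polynomial at $(k,\zeta)$ as an analytic function of $k$. On a small disc around a suitable large integer, its roots are analytic in $k$. Let $h$ be a root and let $k$ be a large integer in this disc. For large $j$, the number
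\[
h(k+2p^j)-2h(k+p^j)+h(k)
\]
is an integer of size $O(p^j)$ and of valuation at least $2j-C$. So it vanishes, and $h''(k)=0$. Thus $h(k)=mk+b$ with $m,b\in\Q$. The resulting factorization of the Sen polynomial extends to $\W$. Then $mk+b\in\Z$ for all large integers $k$, so $m,b\in\Z$.
\end{proof}

We order the roots so that $m_1\geq\dots\geq m_d$.

\begin{lemma}\label{lem:sen}
For irrational $y>0$, the space $V\otimes\CC_y$ has a $G_{\Qp}$-stable flag with graded pieces $\CC_y(\kappa^{m_i}\chi^{b_i})$. Each of these lines also occurs as a subspace.
\end{lemma}
\begin{proof}
Let $S_y\subset\CC_y$ be the subfield of series with coefficients in $\Qp$. By Sen theory over a large closed disc in $\W$, the space $V\otimes\CC_y$ descends to a semilinear representation of $\Gamma$ over $S_y(\mu_{p^n})$ for some $n$. The Sen operator commutes with $\Gamma$ and has the eigenvalues $h_i\in S_y$. After twisting by $\kappa^{-m_i}\chi^{-b_i}$, an open subgroup of $\Gamma$ acts trivially on the eigenspace of $h_i$. By Hilbert 90 this twisted eigenspace has an invariant basis once $n$ is enlarged. We repeat the argument on the quotient to get the flag.
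\end{proof}

For an arithmetic point $x=(k,\zeta)$ we let $p^n$ be the order of $\zeta$, always with $n\geq2$. Then $w(x)$ is a uniformizer of $E=\Qp(\zeta)$. We write $H=H_{E,r}$ with $r$ irrational.

\begin{lemma}\label{lem:jordan}
There is a finite Galois extension $L/\Qp$ containing $\mu_q$ with the following property. If $x=(k,\zeta)$ and $V_x$ is de Rham, then $I_L$ acts on $D_{\pst}(V_x)$ through $\bigoplus_{i=1}^d\zeta^{\nu_i}$ for some $\nu_i\in\Hom(G_L,\Zp)$.
\end{lemma}
\begin{proof}
Let $\Theta$ be the finite image of inertia in the Weil-Deligne representation of $V_x$. By Jordan's theorem it has a normal abelian subgroup of index at most some $c=c(d)$. The subgroup $\Theta'$ generated by the $c!$-th powers is therefore abelian, characteristic, and of index bounded in terms of $d$. The $d!$-th power of a Frobenius element fixes the characters of $\Theta'$ which occur. As $\Qp$ has finitely many extensions of each degree, there is a fixed $L'$ such that $I_{L'}$ acts through a sum of characters $\theta_i$ of $\OO_{L'}^\times$.

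Characteristic polynomials of inertia have coefficients in $E$, so the values of $\theta_i$ have degree at most $d$ over $E$. Fix a torsion-free open subgroup $U\subset\OO_{L'}^\times$ and a power $p^a\geq d$. Then $\theta_i(U^{p^a})\subset\mu_{p^n}$. As $U^{p^a}$ is a free $\Zp$-module, $\theta_i=\zeta^{\nu_i}$ on it for some $\nu_i:U^{p^a}\to\Zp$. It suffices to choose $L\supset L'$ so that the norm of $\OO_L^\times$ lies in $U^{p^a}$.
\end{proof}

Filtering $D_{\pst}(V_x)$ by the kernels of the powers of the monodromy operator, and using that $t$ is invertible in $H$, we see that $V_x\otimes_EH$ has an $I_L$-stable flag with graded pieces $H(\zeta^{\nu_i})$. The flag can be chosen to begin with any one of these lines. Note also that $\kappa_x=\chi^k\zeta^\ell$ on $G_L$, so that a power of $t$ identifies $H(\zeta^{m\ell})$ with $H(\kappa_x^m)$.

\begin{prop}\label{prop:type}
After enlarging $L$, there is $n_0$ with the following property. If $x=(k,\zeta)$ with $n\geq n_0$ and $V_x$ is de Rham, then $I_L$ acts on $D_{\pst}(V_x)$ through $\bigoplus_{i=1}^d\zeta^{m_i\ell}$.
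\end{prop}
\begin{proof}
The space $V_x(\zeta^{-\nu_i})\otimes H$ has an $I_L$-invariant vector, and $\zeta^{-\nu_i}$ is congruent modulo $p$ to the value at $x$ of $(1+w)^{-\nu_i}$. By Lemma \ref{lem:tilt}, $V((1+w)^{-\nu_i})\otimes\CC_y$ has a $1/p$-invariant vector for some irrational $y\leq p^{1-n}$. We have $\chi\equiv1\bmod p$ on $G_L$. So by Lemmas \ref{lem:flag} and \ref{lem:sen}, there is $j$ such that $\CC_y((1+w)^{m_j\ell-\nu_i})$ has a $1/(pd)$-invariant vector. Lemma \ref{lem:tate} gives
\[
v(m_j\ell-\nu_i)\geq n-C.
\]
Hence $\zeta^{m_j\ell-\nu_i}$ defines a character of $\OO_L^\times$ of bounded order. There are finitely many such characters, and we enlarge $L$ to kill them. Then $I_L$ acts on $D_{\pst}(V_x)$ through $\bigoplus\zeta^{\mu_i\ell}$, where each $\mu_i$ is one of the $m_j$.

Conversely, fix $j$. By Lemma \ref{lem:sen}, $V(\kappa^{-m_j})\otimes\CC_y$ has a $1$-invariant vector. By Lemma \ref{lem:tilt}, so does $V_x(\kappa_x^{-m_j})\otimes H$. The latter has a flag with graded pieces $H(\kappa_x^{\mu_i-m_j})$. For large $n$, Lemma \ref{lem:flag} and Corollary \ref{cor:noinv} show that $m_j=\mu_i$ for some $i$.

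Thus the sets $\{\mu_i\}$ and $\{m_j\}$ coincide. We apply this to all the $\wedge^cV$, with a common $L$. For large $n$, the characters $\zeta^{m\ell}$ of $I_L$ are distinct for $m$ in any given finite set. So for every $c$, the largest sum of $c$ of the $\mu_i$ equals the largest sum of $c$ of the $m_j$. Hence the multiplicities agree as well.
\end{proof}

For $x$ as in the proposition, put
\[
\DD_m(x)=D_{\st,L}(V_x\otimes\kappa_x^{-m}).
\]
We only use this for $m\in\{m_1,\dots,m_d\}$ and for large $n$. Its dimension over the field $L_0\otimes E$ is then the number of $i$ with $m_i=m$.

\section{Interpolation of Frobenius eigenvalues}

We call $V$ \emph{normalized} if $m_1=b_1=0$ and $m_i<0$ for $i\geq2$. We call $c$ a \emph{break} if $c=d$ or $m_c>m_{c+1}$. For each break $c$, the representation
\[
V^{(c)}=\wedge^cV\otimes\kappa^{-(m_1+\dots+m_c)}\chi^{-(b_1+\dots+b_c)}
\]
is normalized.

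\begin{prop}\label{prop:bounded}
Let $V$ be normalized. Let $\zeta$ be as in Definition \ref{def:adr} and of sufficiently large order, let $k_0$ be sufficiently large, and put $x_j=(k_0+p^j,\zeta)$. Then the slope of $\DD_0(x_j)$ is bounded as $j\to\infty$.
\end{prop}
\begin{proof}
Fix an irrational $r$. Let $x=(k,\zeta)$ with $k\geq k_0$. The weights of $V_x$ are non-positive, so by (A) a generator $e_x$ of $\DD_0(x)$ lies in $V_x\otimes\widetilde{\mathbf B}^+_{\rig}$. Let $s_x$ be its slope. The Gauss valuation of $e_x$ is concave in the radius, and it increases by $s_x$ when the radius is multiplied by $p$. Therefore
\begin{equation}\label{eq:slope}
\frac{s_x}{(p-1)r}\leq\omega(e_x)\leq\frac{ps_x}{(p-1)r}.
\end{equation}
By weak admissibility $0\leq s_x\leq Ck$, where $C$ depends only on the $m_i$ and $b_i$.

Now let $x=(k_0,\zeta)$ and $x'=x_j$ with $p^j\geq k_0$, and put $N=n+j$. The ideal of $(k,\zeta)$ in $\Lambda$ is generated by
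\[
\sum_{i=0}^{p-1}\big((1+w)(1+q)^{-k}\big)^{ip^{n-1}}.
\]
These generators for $x$ and $x'$ are congruent modulo $p^N$. Multiplying a $\Lambda$-basis of $V^\circ$ by the $w^a$ with $0\leq a<[E:\Qp]$ gives $\Zp$-bases of both $V_x^\circ$ and $V^\circ_{x'}$. The resulting identification of these lattices is equivariant modulo $p^N$. It extends to an $H_r$-linear isometry $V_x\otimes_EH\to V_{x'}\otimes_EH$, and the image $\tilde e$ of $e_x$ is $(N-1)$-invariant for $G_L$.

The quotient of $V_{x'}\otimes H$ by $He_{x'}$ has a flag with graded pieces $H(\kappa_{x'}^{m_i})$, $i\geq2$. For large $n$ it has no $1$-invariant vector, by Lemma \ref{lem:flag} and Corollary \ref{cor:noinv}. So there is $f\in H$ with
\[
v_r(\tilde e-fe_{x'})\geq v_r(\tilde e)+N-2.
\]
As $e_{x'}$ is $G_L$-invariant, $f$ is $(N-2)$-invariant for $G_L$. Moreover $\omega(f)=\omega(e_x)-\omega(e_{x'})$, so $|\omega(f)|\leq Cp^j$ by \eqref{eq:slope}. By Lemma \ref{lem:winding}, either $\omega(f)=0$ or $|\omega(f)|\geq p^{n+j-C}$. Both constants are independent of $n$ and $j$. For large $n$ we conclude that $\omega(f)=0$, and then $s_{x'}\leq ps_x$ by \eqref{eq:slope}.
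\end{proof}

The next lemma uses the same locus as Kisin's finite slope space \cite{Ki}.

\begin{lemma}\label{lem:cont}
Let $F$ and $K'$ be finite over $\Qp$, and let $U$ be an $\OO_F[[w]]$-adic representation of $G_{K'}$. Let $\mathcal E(x)$ be the set of Frobenius eigenvalues on $D^+_{\crys,K'}(U_x)$. Suppose given distinct points $z_j$ in a closed subdisc of $\W$, and elements $a_j\in\mathcal E(z_j)$ of bounded valuation. Then there is a monic squarefree $P\in\OO_F[[w]][Y]$ with nonzero constant term such that
\begin{enumerate}
\item[(1)] $P(z_j,a_j)=0$ for almost all $j$;
\item[(2)] for every $x$, the nonzero roots of $P(x,Y)$ lie in $\mathcal E(x)$.
\end{enumerate}
\end{lemma}
\begin{proof}
By (B), applied to the unramified twists of $D_{\rig,K'}(U)$, the pairs $(x,a^{-1})$ with $a\in\mathcal E(x)$ form an analytic subset $\mathcal Z$ of $\W\times\mathbb G_m$. Since $v(a)\geq0$, it is closed in $\W\times\mathbb A^1$. Its fibers over $\W$ are finite. Let $\mathcal Z_1$ be the union of its components of dimension one. The points $(z_j,a_j^{-1})$ lie in an affinoid, so almost all of them lie in $\mathcal Z_1$.

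Let $X$ be the coordinate on $\mathbb A^1$, and let $\mathbb D\subset\W$ be a closed disc. After a finite extension of scalars, $\mathbb D\times\{|X|\leq p^M\}$ is a polydisc. On it $\mathcal Z_1$ has a reduced equation $Q_M$, which we normalize by $Q_M(w,0)=1$. The ratio $Q_{M+1}/Q_M$ is a unit on this polydisc and equals $1$ at $X=0$, so $|Q_{M+1}/Q_M-1|\leq|X|p^{-M}$. Hence the $Q_M$ converge to a reduced equation $Q$ of $\mathcal Z_1$ on $\mathbb D\times\mathbb A^1$.

For each $x$, the entire function $Q(x,X)$ has finitely many zeros and is therefore a polynomial. There are uncountably many $x$, while each nonzero coefficient of $Q$ has finitely many zeros. So $Q$ is a squarefree polynomial in $X$. It is determined by $\mathcal Z_1$, so it descends to $F$ and is independent of $\mathbb D$. Its coefficients are analytic on $\W$ and bounded by $1$, hence lie in $\OO_F[[w]]$. We take for $P$ the reciprocal polynomial.
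\end{proof}

We return to a general $V$. We fix $\zeta$ and $k_0$ for which Proposition \ref{prop:type} applies to all exterior powers of $V$ and Proposition \ref{prop:bounded} applies to all the $V^{(c)}$.

\begin{prop}\label{prop:sigma}
There are a normal domain $\II'$ finite over $\Lambda$, a finite set $\Sigma\subset(\Frac\II')^\times$, and a convergent sequence $Z$ of points of $\II'[1/p]$ lying over distinct $x_j$, such that
\begin{enumerate}
\item[(1)] the elements of $\Sigma$ have no zero or pole on $Z$ or at its limit;
\item[(2)] for $z\in Z$, every Frobenius eigenvalue on every $\DD_m(z)$ is $\beta(z)$ for some $\beta\in\Sigma$.
\end{enumerate}
\end{prop}
\begin{proof}
By Proposition \ref{prop:bounded}, the sum of the slopes of each $\DD_m(x_j)$ is bounded. Fix $m$, and let $c$ be the number of $i$ with $m_i>m$. Let $\Delta_j$ be the product of the Frobenius eigenvalues on all $\DD_{m'}(x_j)$ with $m'>m$. Choose $b$ so that
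\[
U=\wedge^{c+1}V\otimes\kappa^{-(m_1+\dots+m_{c+1})}\chi^{-b}
\]
has non-positive weights at all $x_j$. Up to a fixed power of $p$, the eigenvalues on $D_{\st,L}(U_{x_j})$ are the $\Delta_ja$, where $a$ runs over the eigenvalues on $\DD_m(x_j)$. They have valuation $\geq0$. So the slopes of $\DD_m(x_j)$ are bounded below, and hence bounded.

Each eigenvalue on $D_{\st,L}(U_{x_j})$ is a bounded power of $p$ times an eigenvalue on the kernel of monodromy, which is $D^+_{\crys,L}(U_{x_j})$. We apply Lemma \ref{lem:cont} to $U$, and to $V^{(c)}$ if $c>0$. It shows that for large $j$, both $\Delta_ja$ and $\Delta_j$ are roots of the specialization at $x_j$ of a fixed monic polynomial over $\Lambda[1/p]$. Choose $\II'$ so that these polynomials split, for all $m$, and let $\Sigma$ be the set of ratios of their nonzero roots.

The $x_j$ converge, so some subsequence lifts to a convergent sequence $Z$. We discard finitely many points of $Z$ and the elements of $\Sigma$ which are needed only finitely often. Every remaining element has bounded valuation along a subsequence of $Z$, so it has no zero or pole at the limit.
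\end{proof}

We may assume that $\II'[1/p]$ contains $L$ and $\zeta$. Let $\mathcal X$ be the generic fiber of $\mathrm{Spf}\,\II'$ with the finitely many zeros and poles of the elements of $\Sigma$ removed. It is a smooth connected curve \cite[\S7.3]{dJ}.

\begin{prop}\label{prop:filtration}
For every affinoid subdomain $M(S)$ of $\mathcal X$, the module $D_{\rig,L}(V_S)[1/t]$ has an increasing $\Gamma_L$-stable filtration whose $i$-th graded piece is $\R_{L,S}[1/t](\kappa^{m_i})\otimes_S\LL_i$. Here $\LL_i$ is an invertible $S$-module with trivial action.
\end{prop}
\begin{proof}
We may enlarge $M(S)$ so that it is connected and contains $Z$. We prove the assertion, by induction on the rank, for every $(\varphi,\Gamma_L)$-module $D$ over $S$ and every subsequence $(m_i)_{i\geq i_0}$ with the following properties.
\begin{enumerate}
\item[(i)] For each embedding of $L$, the Sen weights of $D$ are the $m_i\kk$ plus integers.
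\item[(ii)] For infinitely many $z\in Z$, the fiber $D_z$ is de Rham, and for each $m$ in the sequence the module $D_{\st,L}(D_z(\kappa_z^{-m}))$ has rank $\#\{i\geq i_0:m_i=m\}$ and Frobenius eigenvalues in $\Sigma(z)$.
\end{enumerate}
Let $m=m_{i_0}$. For $z$ as in (ii), $D_z(\kappa_z^{-m})[1/t]$ contains a $\Gamma_L$-invariant Frobenius eigenvector. The order of a pole of an invariant section is a Sen weight, and by (i) the Sen weights of $D_z(\kappa_z^{-m})$ are bounded above by an integer $b$ independent of $z$. So the eigenvector lies in the fiber of $D_1=t^{-b}D(\kappa^{-m})$. For infinitely many $z$ its eigenvalue is given by the same $\beta\in\Sigma$.

Let $\R_\beta$ be the unramified module of rank one with Frobenius eigenvalue $\beta$. By (B), $H^0(D_1\otimes\R_\beta^{-1})$ has a direct summand $\LL$ of rank one, and the map $\R_\beta\otimes\LL\to D_1$ is nonzero on every fiber. Applying (C) to the dual map, we obtain a $(\varphi,\Gamma_L)$-module $D'$ and an exact sequence
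\[
0\to\R_\beta[1/t](\kappa^m)\otimes\LL\to D[1/t]\to D'[1/t]\to0
\]
which stays exact on fibers.

It remains to check (i) and (ii) for $D'$ and $(m_i)_{i>i_0}$. Property (ii) follows from the exactness of $D_{\pst}$ on de Rham modules \cite{B08}. At every point $x$, the Sen weights of $D'_x$ are the $m_i\kk(x)$, $i>i_0$, plus integers. As there are uncountably many $x$, the same integers occur infinitely often. This gives (i).
\end{proof}

\section{Vanishing of the slope}

In this section $V$ is normalized, $x_j$ is the sequence of Proposition \ref{prop:bounded}, and $F=\Qp(\zeta)$. The group $I_{\Qp}$ acts on the line $D_{\pst}(V_{x_j})^{I_L}$ by a character which extends to a character $\psi:\Gamma\to F^\times$ of finite order. There are finitely many possibilities for $\psi$, so we may pass to a subsequence on which it is constant. We replace $V$ by $V\otimes\psi^{-1}$, and enlarge $L$ so that $\psi$ is trivial on $G_L$. Then $D^+_{\crys,\Qp}(V_{x_j})$ is a line, and its slope is bounded.

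We apply Lemma \ref{lem:cont} with $K'=\Qp$. If $\kk(x)\notin\Q$, then $V_x$ has only one integral Sen weight, so $\mathcal E(x)$ has at most one element. Hence $P=Y-\alpha$ with $0\neq\alpha\in\OO_F[[w]]$. The goal of this section is the following statement.

\begin{prop}\label{prop:unit}
The element $\alpha$ is a unit of $\OO_F[[w]]$.
\end{prop}

Let $M(S)\subset\W$ be a closed annulus with coordinate $z=w-w_0$ on which $\alpha$ has no zero. By (B), $D_{\rig}(V_S)^{\Gamma=1,\varphi=\alpha}$ is free of rank one, and a generator $e$ is nonzero in every fiber. Expand $e=\sum_i f_iz^i$, where the $f_i$ are vectors of periods, using a basis of $V^\circ$. For $y$ in the range of $v(z)$ and for small $r$, put
\[
u(y,r)=\min_i\big(iy+v_r(f_i)\big).
\]
Here $v_r$ is extended to coefficients in $F$ as the tensor product valuation. The function $u$ is concave in the pair $(y,r)$. If $v_y(\alpha)$ denotes the Gauss valuation of $\alpha$ on the circle $v(z)=y$, which is affine in $y$, then
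\begin{equation}\label{eq:fe}
u(y,pr)=u(y,r)+v_y(\alpha).
\end{equation}
This extends $u$ to a concave function defined for all $r>0$. For rational $y$ and fixed $r$, we have $u(y,r)=v_r(e(x))$ for \emph{generic} $x$ on the circle $v(z)=y$, that is, for $x$ outside finitely many residue discs.

We first exclude zeros of $\alpha$. This is a local analogue of the properness theorem of Diao and Liu \cite{DL}, with a different proof.

\begin{lemma}\label{lem:nozero}
The function $\alpha$ has no zero in $\W$.
\end{lemma}
\begin{proof}
Suppose that $\alpha$ vanishes to order $\lambda\geq1$ at $w_0$. In this proof we enlarge $F$ as needed. Put $z=w-w_0$, and choose a closed disc $M(S_0)$ around $w_0$ on which $\alpha/z^\lambda$ and $(\kk-\kk(w_0))/z$ are units. Choose a small $r_0\in p^{\Z}$ and put $J=[r_0/p,pr_0]$. After shrinking the disc, $D_{\rig}(V_{S_0})^J$ has a basis. Gauss valuations of coordinates in this basis differ from $v_r$ by a bounded amount. Below, $y=v(z(x))$ is large and all constants are independent of $x$.

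The function $t$ has a zero $T_0$ on the circle of radius $r_0$. Put $X=T-T_0$, and expand the coordinate vector of $e(x)$ as $\sum_{j\geq0}e_jX^j$. The Lie algebra of $\Gamma$ acts on functions by $\nabla=t(1+T)\,d/dT$, and $t(1+T)=X+O(X^2)$. So the equation $\nabla e=0$ takes the form
\begin{equation}\label{eq:rec}
(j+A_0)e_j=-\sum_{i=1}^jA_ie_{j-i}.
\end{equation}
Here $A_i$ is a matrix over $S_0$ of valuation at least $-C(i+1)$, and $A_0$ has the eigenvalues $h_1=0,h_2,\dots,h_d$.

\emph{Step 1: for generic $x$ on its circle, $|v_{r_0}(e(x))-v(e_0)|\leq Cy$.} Let $f$ be a coordinate of $e(x)$ of least valuation at $r_0$. Clearly $v_{r_0}(f)\leq v(e_0)$. Since $\varphi e=\alpha e$, the valuation of $f$ at both ends of $J$ is at least $v_{r_0}(f)-Cy$. By the theory of Newton polygons, $f$ has at most $C_1y$ zeros on the circle of radius $r_0$. Hence the Gauss valuation of $f$ is attained by a term of degree $j\leq C_1y$ of its Taylor series at $T_0$. For this $j$ we have $v_{r_0}(f)\geq v(e_j)$. On the other hand, \eqref{eq:rec} gives
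\[
v(e_j)\geq v(e_0)-Cj-\sum_{i=2}^d\sum_{a=1}^jv\big(a+h_i(x)\big).
\]
For generic $x$, every term with $a\leq C_1y$ is at most $y+C$. If the largest term for a given $i$ occurs at $a_0$, the other terms are at most $v(a-a_0)$, and these add up to at most $j$. So $v(e_j)\geq v(e_0)-Cy$, as required.

\emph{Step 2: there are arbitrarily large $Y\in p^{\Z}$ such that $e_0\neq0$ whenever $Y\leq y\leq Y^2$.} If $e_0=0$, then $e(x)$ generates a submodule which is not saturated. Its saturation is generated by $t^{-j}e(x)$ for some $j\geq1$ \cite{Col}. Then $h_i(x)=-j$ for some $i\geq2$. Also $j\leq v(\alpha(x))\leq Cy$, because $D_{\rig}(V_x)$ is \'etale. Let $x\neq x'$ be two such points with the same $i$ and with $y\leq y'$. Then $j-j'$ is a nonzero integer of valuation at least $y-C$ and of size at most $Cy'$, so $p^{y}\leq Cy'$. For large $Y_0$ there are therefore fewer than $d$ such points with $Y_0\leq y\leq Y_0^{4^d}$. One of the $2d$ numbers $Y=Y_0^{2^l}$, $0\leq l<2d$, then has the required property.

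\emph{Step 3.} The kernel of $A_0$ in $S_0^d$ is generated by a nowhere vanishing vector $s_0$. Take $Y=p^a$ as in Step 2. On the annulus $Y\leq y\leq Y^2$ we can normalize $e$ so that $e_0=s_0$. Step 1 gives $|u(y,r_0)|\leq Cy$ there, with $C$ independent of $Y$. Put $\mu=(p-1)/(Y-1)$. Then
\[
(pY,pr_0)=(1-\mu)(Y,r_0)+\mu(Y^2,Yr_0).
\]
By \eqref{eq:fe}, $u(Y^2,Yr_0)\geq a(\lambda Y^2-C)-CY^2$ and $u(pY,pr_0)\leq CY$. Concavity now gives $(p-1)a\lambda Y\leq CY$, which is false for large $a$.
\end{proof}

We turn to the boundary of $\W$, and take $z=w$ from now on. Choose $c$ large and $\gamma\in\Gamma_L$ with $\chi(\gamma)=1+p^c$, so that for all small $r$ and all $f$ in the Robba ring of $L$,
\begin{equation}\label{eq:gamma}
v_r(\gamma f-f)\geq v_r(f)+2v_r(T).
\end{equation}
It suffices that $\gamma$ fix the constants and that $\gamma(T_L)/T_L\equiv1\bmod(p,T^3)$, where $T_L$ is a coordinate of this ring. The next lemma refines a computation of Cherbonnier and Colmez \cite{CC}; see also \cite[\S3.1]{KPX}.

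\begin{lemma}\label{lem:bijective}
Fix $m\neq0$. Let $I$ and $J$ be closed intervals sufficiently close to $0$ such that $r\notin(p-1)y\,p^{\Z}$ for all $(y,r)\in I\times J$. Let $M(S)$ be the annulus $v(w)\in I$. Then $\gamma-1$ is bijective on $\R^J_{L,S}[1/t](\kappa^m)$.
\end{lemma}
\begin{proof}
It suffices to show that $\eta\gamma-1$ is bijective on $\R^J=\R^J_{L,S}$, where $\eta=\kappa^m\chi^b(\gamma)$ and $b$ is any integer. Let $a=v(m\ell(\gamma))$. For $I$ close to $0$, independently of $b$, the element $\eta-1$ is a unit of $S$ of valuation $p^ay$.

If $2v_r(T)>p^ay$ on $I\times J$, then $\eta\gamma-1=(\eta-1)+\eta(\gamma-1)$ is bijective by \eqref{eq:gamma}. We reach this case after replacing $J$ by $pJ$ finitely many times, and all intervals met on the way are close to $0$. So we may assume the assertion for $pJ$. We have a $\gamma$-stable decomposition
\[
\R^J=\varphi(\R^{pJ})\oplus\bigoplus_{0<i<p^c,\ p\nmid i}(1+T)^i\varphi^c(\R^{p^cJ}).
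\]
The first summand is covered by the assumption. On the summand of index $i$, the operator becomes
\[
\big(\eta(1+T)^i-1\big)+\eta(1+T)^i(\gamma-1)\qquad\text{on }\R^{p^cJ}.
\]
By hypothesis $p^ay\neq v_r(T)$ on $I\times p^cJ$. So the first term is multiplication by a unit of valuation $\min(p^ay,v_r(T))$. The second term raises valuations by at least $2v_r(T)$. Their sum is therefore bijective.
\end{proof}

\begin{lemma}\label{lem:boundary}
We have $v_y(\alpha)\to0$ as $y\to0$.
\end{lemma}
\begin{proof}
Choose rational numbers $\theta>1$ and $a_1<a_2$ with $(p-1)\theta<a_1$ and $a_2\theta<p(p-1)$. For small rational $y$ put
\[
I=[y,\theta y],\qquad J=[a_1y,a_2\theta y].
\]
These intervals satisfy the hypothesis of Lemma \ref{lem:bijective}. Let $M(S)$ be the annulus $v(w)\in I$, and let $\delta>0$. We claim that, for $y$ small enough, $u$ is within $\delta$ of an affine function on $I\times J$. By \eqref{eq:fe} it suffices to prove this on $I\times J'$, where $J'=p^{-N}J$ and $N$ is as large as we like.

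Put $D=D_{\rig,L}(V_S)^{J'}$. For small $y$, the preimage of $M(S)$ in $\mathcal X$ is $M(S')$ with $S'$ finite and faithfully flat over $S$. Over $S'$ we have the filtration of Proposition \ref{prop:filtration}. By Lemma \ref{lem:bijective}, $\gamma-1$ is bijective on its graded pieces of index $i\geq2$ and on their duals. So $e$ lies in the first step. It generates that step, since each $e(x)$ has no zero outside $t=0$. Hence pairing with $e$ gives a surjection
\[
D^\vee[1/t]\to\R^{J'}_{L,S}[1/t],
\]
and $\gamma-1$ is bijective on its kernel, as we may check over $S'$. There is thus a $\gamma$-invariant $e^*\in D^\vee[1/t]$ with $\langle e^*,e\rangle=1$. For $j\geq1$, the operator $\nabla$ is injective on $t^{-j}D^\vee/t^{1-j}D^\vee$, because its eigenvalues $-j-h_i$ are nonzero in the domain $S$. Therefore $e^*\in D^\vee$.

Define the concave function $u^*$ on $I\times J'$ from $e^*$, as $u$ was defined from $e$. Clearly $u+u^*\leq0$. Suppose that $u+u^*<-\delta$ somewhere. By continuity this happens at some $(y',r)$ with $y'$ rational and $r$ irrational. Choose a generic $x$ on the circle $v(w)=y'$, and let $H=H_{E,r}$ with $E$ large. Since $\langle e^*(x),e(x)\rangle=1$, the kernel of $e^*(x)$ in $V_x\otimes H$ contains a vector $e'$ with
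\[
v_r(e(x)-e')=-v_r(e^*(x))>v_r(e(x))+\delta.
\]
This vector is $\delta$-invariant for the inertia group of $L(\mu_{p^c})$. But the kernel is isomorphic to $(V_x\otimes H)/He(x)$, which has a flag with graded pieces $H(\kappa_x^{m_i})$, $i\geq2$. For small $y$ this contradicts Lemma \ref{lem:flag} and Corollary \ref{cor:noinv}. So $u\leq-u^*\leq u+\delta$. There is an affine function between the concave function $u$ and the convex function $-u^*$, which proves the claim.

Now put
\[
B(y)=u(y,a_2y)-u(y,a_1y).
\]
This does not depend on the annulus or on the generator $e$. The claim gives $B(y)\leq\theta^{-1}B(\theta y)+2\delta$ for all small rational $y$. As $\delta$ is arbitrary, $\limsup_jB(\theta^{-j})\leq0$. On the other hand, concavity in $r$ and \eqref{eq:fe} give
\[
\frac{B(y)}{(a_2-a_1)y}\geq\frac{u(y,pa_2y)-u(y,a_2y)}{(p-1)a_2y}=\frac{v_y(\alpha)}{(p-1)a_2y}.
\]
Since $v_y(\alpha)$ is non-negative and monotone in $y$, it tends to $0$.
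\end{proof}

By Lemma \ref{lem:nozero} and Weierstrass preparation, $\alpha$ is a constant times a unit. By Lemma \ref{lem:boundary}, the constant has valuation $0$. This proves Proposition \ref{prop:unit}.

\section{Proof of the main theorem}

We begin with uniqueness and the easy implication. Let $U$ and $U'$ be families all of whose fibers are de Rham, and let $m\neq m'$. There is no nonzero equivariant map $U(\kappa^m)\to U'(\kappa^{m'})$, as one sees from the Sen weights at the points with $\kk(x)\notin\Q$. So every morphism respects Panchishkin filtrations. In particular they are unique.

Suppose that $V$ has a Panchishkin filtration. The Hodge-Tate weights of $\mathrm{gr}^mV\otimes\kappa^{-m}$ are constant. So for $x$ over $(k,\zeta)$ with $k$ large, all weights of $\mathrm{Fil}^{m+1}V_x$ exceed all weights of $\mathrm{gr}^mV_x$. An extension of de Rham representations with this property is de Rham \cite[Proposition 1.28]{N}. Hence $V$ is arithmetically de Rham.

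Conversely, let $V$ be arithmetically de Rham. View $\mathrm{Ind}_{G_K}^{G_{\Qp}}V$ as a $\Lambda$-adic representation. It is arithmetically de Rham, because $\II[1/p]$ is \'etale over $\Lambda[1/p]$ outside finitely many points. The reflexive hull of its lattice is free over $\Lambda$. A Panchishkin filtration on it is respected by $\II$ and by the $G_K$-equivariant projection onto $V$, so it induces one on $V$. We may therefore assume that we are in the setting of \S2.

Let $c$ be a break. We apply Proposition \ref{prop:unit} to $V^{(c)}$, passing to a subsequence of the $x_j$ and enlarging the Galois extension $L$. The line $D_{\st,L}(V^{(c)}_{x_j})$ lies in $V^{(c)}_{x_j}\otimes\widetilde{\mathbf B}^+_{\rig}$ and has slope $0$. Periods of slope $0$ in $\widetilde{\mathbf B}^+_{\rig}$ lie in $\breve{\Q}_p$. So the $I_L$-invariants of $V^{(c)}_{x_j}$ are nonzero, and they form a line by Proposition \ref{prop:type}. As this holds for infinitely many $j$, the $I_L$-invariants of $V^{(c)}$ form a $G_{\Qp}$-stable direct summand of rank one. We untwist it to a summand $\mathcal N_c$ of $\wedge^cV$.

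Let $D_{c,j}\subset D_{\pst}(V_{x_j})$ be the sum of the isotypic components for the characters $\zeta^{m\ell}$ of $I_L$ with $m\geq m_c$. It has rank $c$, and $D_{\pst}(\mathcal N_{c,x_j})=\wedge^cD_{c,j}$. By the comparison isomorphism, $\mathcal N_{c,x_j}$ satisfies the Pl\"ucker relations for infinitely many $j$. Hence so does $\mathcal N_c$. Thus $\mathcal N_c=\wedge^cV_c$ for a $G_{\Qp}$-stable direct summand $V_c\subset V$ of rank $c$, and $D_{\pst}(V_{c,x_j})=D_{c,j}$.

The $V_c$ are nested, because their fibers at infinitely many points are. Define $\mathrm{Fil}^mV=V_c$ with $c=\#\{i:m_i\geq m\}$, where $V_0=0$. The Sen weights of $V_c$ are $c$ of the $h_i$, and their sum is $h_1+\dots+h_c$. As $c$ is a break, they are $h_1,\dots,h_c$. So $\mathrm{gr}^mV\otimes\kappa^{-m}$ has the constant weights $b_i$, for the indices $i$ with $m_i=m$. Its fiber at $x_j$ is semi-stable over $L$, with associated module $\DD_m(x_j)$.

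The locus where a family is semi-stable over $L$ with weights in a fixed interval is Zariski closed \cite[Th\'eor\`eme B]{BC}, and the $x_j$ are Zariski dense in $\W$. So every fiber of $\mathrm{gr}^mV\otimes\kappa^{-m}$ is semi-stable over $L$. This completes the proof of Theorem \ref{thm:main}. \qed

\end{document}
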